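\documentclass{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hi}{\mathcal{H}_0}
\newcommand{\K}{\mathcal{K}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pt}{[\mathrm{pt}]}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}

\title{Higher index theory for expanders and the distortion of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

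\maketitle

\begin{abstract}
Willett and Yu showed that an expander with large girth has a coarse assembly map that is injective and not surjective. We replace large girth by a condition on individual balls, imposed only along a sequence of radii. For graphs of bounded degree it suffices that balls of radius $L$ have Euclidean distortion $o(L)$, or that their clique minors have $e^{o(L)}$ vertices. No covering spaces are involved, and the embeddings of different balls need not be compatible.

The bounds $O(L)$ and $e^{O(L)}$ hold for all graphs of bounded degree, and they do not suffice: we construct an expander that satisfies the coarse Baum-Connes conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

For a proper, uniformly discrete metric space $X$, taking higher indices defines the \emph{coarse assembly map}
$$
\mu:KX_*(X):=\lim_{R\to\infty}K_*(P_R(X))\to K_*(C^*(X))
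$$
from the $K$-homology of the Rips complexes of $X$ to the $K$-theory of its Roe algebra. One says that $X$ satisfies the \emph{coarse Baum-Connes conjecture} if $\mu$ is bijective, and the \emph{coarse Novikov conjecture} if $\mu$ is injective. See \cite{WYbook} for background and for the applications to topology and scalar curvature. We study $\mu$ for the following spaces, using the terminology of \cite{WY1}.

\begin{definition}
A \emph{space of graphs} $X=\sqcup G_n$ is formed from a sequence of finite connected graphs, each carrying its edge metric, placed so that for every $R$ only finitely many pairs of them are within distance $R$. It has \emph{large girth} if $\mathrm{girth}(G_n)\to\infty$. It is a \emph{weak expander} if $|G_n|\to\infty$ and the normalized Laplacians of the $G_n$ have spectra in $\{0\}\cup[c,2]$ for a fixed $c>0$. An \emph{expander} is a weak expander of bounded degree.
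\end{definition}

The main theorem of Willett and Yu \cite[Theorem 1.5]{WY1} concerns spaces of graphs with large girth. It says that $\mu$ is injective, and that $\mu$ is not surjective if $X$ is a weak expander. Its third part, proved in \cite{WY2}, says that the maximal assembly map is an isomorphism when the degrees are bounded. The related literature runs as follows.
\begin{itemize}
\item Injectivity holds for bounded geometry spaces with a fibred coarse embedding into Hilbert space (Chen--Wang--Yu \cite{CWY13}, Finn-Sell \cite{FS}) or into $l^p$ (Guo--Luo--Wang--Zhang \cite{GLWZ}). It also holds for those with a coarse embedding into a Banach space with Property (H) \cite{CWY15}, for box spaces of linear groups \cite{GTY}, and for random graphs \cite{Wil}. There are further results on fibrations, products and embeddings into Hadamard manifolds \cite{DGWY,GLW}. A recent preprint \cite{OAI} shows that injectivity fails for some space of graphs of bounded degree.
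\item Counterexamples to surjectivity go back to Higson \cite{H99} and Higson--Lafforgue--Skandalis \cite{HLS}. A non-compact ghost projection lies outside the image of $\mu$ if $X$ has asymptotically faithful covers with uniform operator norm localization \cite[Theorem 6.1]{WY1}. Khukhro--Li--Vigolo--Zhang \cite{KLVZ}, building on \cite{FS}, prove that surjectivity fails for asymptotic expanders with a fibred coarse embedding into Hilbert space.
\end{itemize}

Large girth can be checked one ball at a time. The general criteria above use a global structure instead: a covering space, or a system of local embeddings that agree up to isometry on overlaps. Conditions on individual balls were introduced by Pillon \cite{Pil} and by Deng--Guo--Wang--Zhang \cite{DGWZ}, under the names coarse amenability and coarse embeddability \emph{at infinity}. We know of no earlier theorem about $\mu$ that assumes only the latter. The following condition is weaker still. All our balls are closed.

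\begin{definition}\label{spread}
Let $E$ be a real Banach space, $G$ a finite connected graph and $L>0$. The \emph{spread} $s_E(G,L)$ is the supremum of the $\kappa\in[0,L]$ such that, for every $w\in G$, there is a $1$-Lipschitz map $f_w:B(w,3L)\to E$ with
$$
d(x,y)>L\quad\Longrightarrow\quad\|f_w(x)-f_w(y)\|\geq\kappa .
$$
A space of graphs has \emph{unbounded spread in $E$} if
$$
\sup_{L>0}\ \liminf_{n\to\infty}\ s_E(G_n,L)=\infty .
$$
\end{definition}

Maps belonging to different centres or different radii are unrelated, and the good radii may be arbitrarily sparse. The next definition serves only to treat bounded degree and large girth together; each of them implies it.

\begin{definition}\label{tame}
A metric space is \emph{$(q,m,S)$-decomposable} if it has a partition into sets of diameter at most $S$, coloured with $m$ colours so that distinct sets of one colour are more than $q$ apart. A space of graphs is \emph{tame} if for every $q$ there are $m$ and $S$ with the following property: for each $L$ and all sufficiently large $n$, every ball of radius $L$ in $G_n$ is $(q,m,S)$-decomposable.
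\end{definition}

Here is our main result. Property (H) of Kasparov and Yu is recalled in Definition \ref{H}; Hilbert space and the spaces $l^p$, $1\leq p<\infty$, have it. We write $I_G\subseteq C^*(X)$ for the ideal of ghost operators and $\pt\in KX_0(X)$ for the class of a point.

\begin{theorem}\label{main}
Let $X$ be a tame space of graphs with unbounded spread in a Banach space with Property (H).
\begin{enumerate}[(i)]
\item The coarse assembly map for $X$ is injective.
\item If $\mu(x)$ lies in the image of $K_*(I_G)$, then $x$ is an integer multiple of $\pt$. In odd degree this means $x=0$.
\item If $p\in C^*(X)$ is a non-compact ghost projection, then $[p]$ is not in the image of $\mu$, and the cokernel of $\mu$ contains a copy of $\prod\Z/\oplus\Z$. Such a $p$ exists if $X$ is an expander, or if $X$ is a weak expander whose girths are finite and tend to infinity.
\end{enumerate}
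\end{theorem}

Spaces with large girth satisfy the hypotheses whatever their degrees, so Theorem \ref{main} contains the first two parts of \cite[Theorem 1.5]{WY1}. (That the girths are finite is implicit there; a sequence of stars must be excluded.) For spaces of graphs of bounded degree it also contains the results on $\mu$ quoted above for covers, for fibred embeddings into Hilbert space and $l^p$, and for Property (H). We do not claim to recover the results of \cite{DGWY,GLW}, and we treat only spaces of graphs.

Two familiar invariants give concrete criteria. Suppose that all degrees are at most $D\geq2$. Let $c_n(L)$ be the largest Euclidean distortion of a ball of radius $L$ in $G_n$. Let $h_n(L)$ be the largest $t$ such that the subgraph induced on some such ball has the complete graph $K_t$ as a minor. Put $c(L)=\limsup_n c_n(L)$ and $h(L)=\limsup_n h_n(L)$. For $L\geq 1$ one always has
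\begin{equation}\label{trivial}
c(L)\leq 2L,\qquad \log h(L)\leq (L+1)\log D ,
\end{equation}
and large girth says precisely that $h(L)\leq 2$ for every $L$.

\begin{corollary}\label{cor}
The conclusions of Theorem \ref{main} hold for a space of graphs of bounded degree under any one of the following assumptions:
\begin{enumerate}[(i)]
\item $\liminf_{L\to\infty}c(L)/L=0$;
\item $\liminf_{L\to\infty}(\log h(L))/L=0$;
\item $X$ coarsely embeds at infinity into a Banach space with Property (H).
\end{enumerate}
\end{corollary}

To disprove surjectivity, the good radius may even depend on the graph, and nothing need be known about smaller balls.

\begin{theorem}\label{onescale}
Let $X=\sqcup G_n$ be an expander with degrees at most $D$, and let $E$ have Property (H). If
$$
\sup\big\{s_E(G_n,L)~\big|~n\in\N,\ 0<L\leq\tfrac12\log_D|G_n|\big\}=\infty ,
$$
then the class of the Kazhdan projection of $X$ is not in the image of $\mu$.
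\end{theorem}

Assumptions (i) and (ii) of Corollary \ref{cor} ask only that the trivial bounds \eqref{trivial} be beaten by an unbounded factor. One might suspect that no assumption is needed, and that surjectivity fails for every expander. This is false.

\begin{theorem}\label{sharp}
There is an expander for which the coarse assembly map is an isomorphism. For any $\epsilon>0$ it can be chosen with $\limsup_{L\to\infty}(\log h(L))/L\leq\epsilon$.
\end{theorem}

Thus $0$ cannot be replaced by any positive number in Corollary \ref{cor} (ii). We have not seen an expander satisfying the coarse Baum-Connes conjecture in the literature.

In bounded degree, Theorem \ref{main} also gives injectivity of the maximal assembly map. Its surjectivity does not extend to our setting, because of box spaces of property (T) groups such as $SL_3(\Z)$ \cite{WY2}. Appendix \ref{maxsec} shows that the degree bound in the third part of \cite[Theorem 1.5]{WY1} cannot be removed either.

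Several of our tools are borrowed. Detecting indices with slowly varying Bott classes is the method of Connes--Gromov--Moscovici \cite{CGM}, Yu \cite{Yu00} and Kasparov--Yu \cite{KY}. Mixing incompatible data by convexity is in the spirit of Higson's argument for exact groups \cite{H00} and its extensions \cite{STY,Mao}. Playing the rank of a ghost against its local invisibility is due to Higson \cite{H99}. Sparse sets of good scales are exploited, through covers, in the injectivity theorem of Alekseev and Finn-Sell for lacunary hyperbolic groups \cite{AF}. The new ingredient is Proposition \ref{dual}. It represents the duality class of a Rips complex by slowly varying projections, using only the maps $f_w$ at a single scale.

\subsection*{Outline of the paper}

Section \ref{geomsec} gives examples and reduces Corollary \ref{cor} to Theorem \ref{main}. Section \ref{asssec} records the standard facts on assembly that we use. Section \ref{dualsec} constructs the slowly varying duality classes, and Section \ref{ghostsec} pairs them with the Roe algebra and shows that the pairing annihilates ghosts. Theorems \ref{main} and \ref{onescale} are proved in Section \ref{mainsec}, and Theorem \ref{sharp} in Section \ref{sharpsec}.

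\section{Spread and graphs}\label{geomsec}

This section is purely metric. We write $s=s_{l^2}$. We will use the fact that geodesics between points of $B(w,3L)$ stay in $B(w,6L)$. Consequently a map on $B(w,6L)$ that changes by at most $1$ along each edge is $1$-Lipschitz on $B(w,3L)$.

\begin{examples}\label{ex}
\begin{enumerate}[(i)]
\item Bounded degree implies tameness: partition into singletons and colour greedily.
\item Large girth implies tameness and unbounded spread in $l^2$. Indeed, for fixed radius and large $n$, each ball in $G_n$ is isometric to a tree rooted at its centre. Sending $x$ to the indicator function of the set of edges between $x$ and the root gives $\|f(x)-f(y)\|=d(x,y)^{1/2}$. Hence $\liminf_n s(G_n,L)\geq\sqrt L$ for $L\geq1$.

For an integer $q\geq1$, group the vertices with depth in $[kq,(k+1)q)$ according to their ancestor at depth $\max\{(k-1)q,0\}$, and colour by the parity of $k$. This shows that trees are $(q,2,4q)$-decomposable.
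\item The space $X$ \emph{coarsely embeds at infinity} into $E$ \cite{DGWZ} if there are non-decreasing functions $\rho_\pm$ tending to infinity such that, for every $R$ and all large $n$, each ball of radius $R$ in $G_n$ has a map $f$ to $E$ with
$$
\rho_-(d(x,y))\leq\|f(x)-f(y)\|\leq\rho_+(d(x,y)).
$$
We may assume $\rho_+(1)>0$. Then $\liminf_n s_E(G_n,L)\geq\min\{L,\rho_-(L)/\rho_+(1)\}$, so the spread is unbounded. The local trivializations of a fibred coarse embedding supply such maps.
\item Suppose $X$ has bounded degree and an asymptotically faithful covering sequence with uniform operator norm localization, as in \cite[Theorem 6.1]{WY1}. The coarse disjoint union of all the balls in all the covers has bounded geometry and operator norm localization. It therefore has property A \cite{Sako}, and so embeds coarsely in $l^2$ \cite{Yu00}. Thus (iii) applies to $X$.
\end{enumerate}
\end{examples}

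\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{main}]
The space is tame by Example \ref{ex} (i), and case (iii) is Example \ref{ex} (iii). Case (i) follows from the inequality $s(G_n,L)\geq L/c_n(3L)$.

For case (ii) we use a theorem of Conroy and Filtser \cite{CF}, in the following form. There is an absolute constant $C$ such that, for all $t\geq 2$ and $L>0$, each finite graph without a $K_t$ minor has a random partition into sets of diameter at most $L$ that separates the ends of any given edge with probability at most $\eta:=C(\log t)/L$.

Apply this to the subgraph induced on $B(w,6L)\subseteq G_n$, with $t=h_n(6L)+1$. Let $f(x)$ be the vector indexed by pairs $(\mathcal P,Y)$, where $\mathcal P$ is a partition and $Y\in\mathcal P$, whose entry is $(\mathrm{Prob}(\mathcal P)/2)^{1/2}$ if $x\in Y$ and $0$ otherwise. Then $\|f(x)-f(y)\|^2$ is the probability that $x$ and $y$ are separated. It is at most $\eta$ on edges and equals $1$ when $d(x,y)>L$. The map $\eta^{-1/2}f$ shows that
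$$
s(G_n,L)\geq\min\Big\{L,\Big(\frac{L}{C\log(h_n(6L)+1)}\Big)^{1/2}\Big\},
$$
so the spread is unbounded.
\end{proof}

Unbounded spread is strictly weaker than embeddability at infinity, even for expanders.

\begin{example}
Let $(H_i)$ be an expander with large girth. After passing to a subsequence, we may assume that $\mathrm{girth}(H_i)>24\ell_k$ whenever $i>k$, where $\ell_k=k+\max_{i\leq k}\diam(H_i)$. The Cartesian products $H_i\times H_j$, $i\leq j$, form an expander $X$.

On a ball of radius $6\ell_k$ in $H_i\times H_j$, take the direct sum of the tree embeddings from Example \ref{ex} (ii) over the factors of index greater than $k$. Points more than $2\ell_k$ apart are more than $\ell_k$ apart in some factor, and that factor has index greater than $k$. Hence $s(H_i\times H_j,2\ell_k)\geq\sqrt{\ell_k}$ for all $i,j,k$, and $X$ has unbounded spread.

On the other hand, each $H_i$ sits isometrically in infinitely many components of $X$. A coarse embedding at infinity into $E$ would therefore embed the $H_i$ equi-coarsely into $E$. This is impossible when $E$ has Property (H) \cite{BGL}. In particular $X$ has neither a fibred coarse embedding into any $l^p$, nor covers as in Example \ref{ex} (iv).
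\end{example}

\begin{definition}[\cite{KY}]\label{H}
A real Banach space $E$ has \emph{Property (H)} if there are increasing sequences of finite dimensional subspaces $E_i\subseteq E$ and $W_i\subseteq l^2$, with $\dim E_i=\dim W_i$ and $\cup E_i$ dense in $E$, and a uniformly continuous map $\psi$ from the unit sphere of $\cup E_i$ to that of $l^2$ which restricts to a map of degree $\pm1$ between the spheres of $E_i$ and $W_i$ for each $i$.
\end{definition}

We fix such data for the rest of the paper. They enter through the following variant of the Mazur map. Euclidean norms are written $|\cdot|$.

\begin{lemma}\label{mazur}
There is a non-decreasing function $\omega$, with $\omega(t)\to0$ as $t\to0$, for which the following holds. For each $i$ and each finite set $G$ there is a continuous proper map $\Psi:l^1(G,E_i)\to l^2(G,W_i)$ of degree $\pm1$ such that $|\Psi(v)|^2=\|v\|$ for all $v$, and
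$$
|\Psi(v)-\Psi(v')|\leq\omega(\|v-v'\|)\quad\text{whenever }\|v\|,\|v'\|\leq1 .
$$
\end{lemma}

\begin{proof}
Put $\Psi_0(a)=\|a\|^{1/2}\psi(a/\|a\|)$ and $\Psi_0(0)=0$. Let $\Psi$ apply $\Psi_0$ in each coordinate. The claims about norm and degree are immediate.

The map $\Psi_0$ is uniformly continuous on the unit ball of $\cup E_i$. Given $\eta>0$, choose $\tau_\eta>0$ so that $\|a-a'\|\leq\tau_\eta$ implies $|\Psi_0(a)-\Psi_0(a')|^2\leq\eta$ on that ball. Then for all $a,a'$,
$$
|\Psi_0(a)-\Psi_0(a')|^2\leq\eta(\|a\|+\|a'\|)+2\|a-a'\|/\tau_\eta .
$$
Indeed, by homogeneity we may take $\|a\|+\|a'\|=1$, in which case the left side is at most $2$. Summing over coordinates shows that $\omega(t)=\inf_\eta(2\eta+2t/\tau_\eta)^{1/2}$ works.
\end{proof}

\section{Roe algebras and assembly}\label{asssec}

Let $X=\sqcup G_n$ be a space of graphs and $\Hi$ a separable infinite dimensional Hilbert space. The algebra $\C[X]$ consists of the bounded operators on $l^2(X,\Hi)$ with finite propagation and compact matrix entries, and $C^*(X)$ is its norm closure. We write $\chi_Y$ for the projection associated to $Y\subseteq X$. Put $\mathcal H_n=l^2(G_n,\Hi)$ and $\K_n=\K(\mathcal H_n)$, and let $\K$ denote the compact operators on $l^2(X,\Hi)$.

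Let $A\subseteq\prod\K_n$ be the closure of the bounded sequences with uniformly bounded propagation. An element of $\C[X]$ has only finitely many non-zero entries between distinct graphs. So $C^*(X)=A+\K$, and sending $T$ to its sequence of compressions $T_n\in\K_n$ gives an isomorphism $C^*(X)/\K\cong A/\oplus\K_n$.

A \emph{cycle} over a $C^*$-algebra $B$ is a matrix $a^0+a$, with $a^0$ scalar and $a$ having entries in $B$, which is a projection or a unitary. It represents $[a^0+a]-[a^0]\in K_0(B)$ or $[a^0+a]\in K_1(B)$ respectively. Matrices that satisfy the relations up to a small error also represent classes, by functional calculus. Lifting cycles gives a natural homomorphism
\begin{equation}\label{coord}
K_*\Big(\frac{\prod B_n}{\oplus B_n}\Big)\to\frac{\prod K_*(B_n)}{\oplus K_*(B_n)}
\end{equation}
for any $C^*$-algebras $B_n$. Taking $B_n=\K_n$, we obtain the rank homomorphism
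$$
\mathrm{rk}:K_0(C^*(X))\to\textstyle\prod\Z/\oplus\Z .
$$

We regard $P_R(G)$ as the set of probability vectors in $\R^G$ whose support has diameter at most $R$. A sequence $(x_n)$ in $\prod_nK_*(P_R(G_n))=K_*(\sqcup_n P_R(G_n))$ defines an element of $KX_*(X)$, which we say it \emph{represents}.

\begin{lemma}\label{basic}
\begin{enumerate}[(i)]
\item The map $K_*(A)\to K_*(C^*(X))$ is onto, and $\mu\pt$ has infinite order.
\item Every $x\in KX_*(X)$ is represented by a sequence $(x_n)$ at some scale $R$.
\item If there is $L\geq R$ such that $x_n$ maps to zero in $K_*(P_L(G_n))$ for all large $n$, then $x$ is a multiple of $\pt$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinate maps show that $K_*(\oplus\K_n)\to K_*(A)$ is injective. So the boundary maps for the ideal $\oplus\K_n\subseteq A$ vanish, and by naturality so do those for $\K\subseteq C^*(X)$. Thus $K_0(\K)$ injects into $K_0(C^*(X))$, and $K_*(A)$ maps onto $K_*(C^*(X)/\K)$. Part (i) follows, because $\mu\pt$ is the class of a rank one projection, which may be taken in $A$.

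For large $N$, the complex $P_R(X)$ is the disjoint union of $P_R(\cup_{n\leq N}G_n)$ and the $P_R(G_n)$ with $n>N$. Any finite subcomplex lies in a single simplex at a larger scale, so a class supported on it becomes a multiple of $\pt$. This gives (ii) and (iii).
\end{proof}

We need two standard facts. The first is the description of assembly and of slant products through localization algebras; see \cite{Yu97,QR,DWW} and \cite[Chapters 6, 7 and 9]{WYbook}. For compact metrizable spaces $P$ and $Z$, we write $x/\theta\in K^*(Z)$ for the slant product of $x\in K_*(P)$ with $\theta\in K^0(P\times Z)$. For locally compact $Z$ we use compactly supported $K$-theory. Signs will be irrelevant.

Fix $R$, and choose countable dense subsets $Z_n\subseteq P_R(G_n)$ containing the vertices. Assign to each point of $Z_n$ a vertex in its support. Grouping the points by their assigned vertex identifies $l^2(Z_n,\Hi)$ with $\mathcal H_n$, so an operator on $\mathcal H_n$ has a propagation in $G_n$ and a propagation in $P_R(G_n)$. Let $\mathcal L_R$ be the closure of the algebra of bounded, uniformly continuous maps $T:[0,\infty)\to A$ such that:
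\begin{itemize}
\item the propagation of $T_n(t)$ in $G_n$ is bounded independently of $n$ and $t$;
\item for each $n$, the propagation of $T_n(t)$ in $P_R(G_n)$ tends to zero as $t\to\infty$.
\end{itemize}
Applying the index construction with finer and finer partitions of unity gives the following.

\begin{fact}\label{loc}
Let $x$ be represented by $(x_n)$ at scale $R$. There is a cycle $a^0+a$ over $\mathcal L_R$ with these properties.
\begin{enumerate}[(i)]
\item The cycle $a^0+a(0)$ represents $\mu(x)$.
\item Let $Z$ be compact and metrizable, and let $e:P_R(G_n)\times Z\to M_k(\C)$ be continuous and projection valued. Let $\tilde e(z)$ be multiplication by $e(\cdot,z)$ on $l^2(Z_n,\Hi)\otimes\C^k$. For large $t$, the approximate cycle $a^0+(a_n(t)\otimes1)\tilde e$ over $C(Z,\K_n\otimes M_k(\C))$ represents $x_n/[e]$.
\end{enumerate}
\end{fact}

Taking $e=1$ gives, in even degree,
\begin{equation}\label{rank}
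\mathrm{rk}(\mu(x))=[\mathrm{ind}(x_n)],
\end{equation}
where $\mathrm{ind}$ is induced by collapsing $P_R(G_n)$ to a point.

The second fact is Poincar\'e duality for an open subset of Euclidean space; see \cite[Section 4]{Kas} and \cite[Chapter 9]{WYbook}.

\begin{fact}\label{pd}
Let $\Omega\subseteq\R^{2l}$ be open, $P\subseteq\Omega$ a compact polyhedron, and $B$ an open convex neighbourhood of $0$ with $P+B\subseteq\Omega$. Let $\theta\in K^0(P\times\Omega)$ be obtained by pulling back a generator of $K^0(B)\cong\Z$ along $(y,z)\mapsto z-y$ and extending by zero. Up to sign, $x\mapsto x/\theta$ is the composition
$$
K_*(P)\to\lim_{C\subseteq\Omega\ \mathrm{compact}}K_*(C)\cong K^*(\Omega)
$$
of the map induced by inclusion with the duality isomorphism.
\end{fact}

\section{Slowly varying duality classes}\label{dualsec}

The obvious representative of the class $\theta$ in Fact \ref{pd} varies rapidly with $y$. The next proposition replaces it by one that is almost constant on large simplices, and still has small support in $y$.

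\begin{proposition}\label{dual}
Let $G$ be a finite connected graph, and suppose that $\kappa:=s_E(G,L)/2\geq64$. Put $r=\sqrt\kappa$. There are an open subset $\Omega$ of a Euclidean space, a projection $b_\infty\in M_k(\C)$, and a continuous projection valued map
$$
e:P_r(G)\times\Omega\to M_k(\C),
$$
equal to $b_\infty$ outside a compact set, with the following properties.
\begin{enumerate}[(i)]
\item If $y,y'$ lie in a common simplex of $P_r(G)$, then $\|e(y,z)-e(y',z)\|\leq\pi\,\omega(4/r)$ for all $z$.
\item For each $z$, the set of vertices $y$ with $e(y,z)\neq b_\infty$ has diameter at most $L$.
\item If $x\in K_*(P_r(G))$ and $x/([e]-[b_\infty])=0$, then $x$ maps to zero in $K_*(P_L(G))$.
\end{enumerate}
\end{proposition}

The parameter will be a pair $z=(u,v)$. The point $u$ selects a mixture of the maps $f_w$, and the vector $v$ then determines a simplex of $P_L(G)$. We compare $u$ with a point $\beta(z)$ of this simplex rather than with $y$. This removes $y$ from the rapidly varying coordinate.

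\begin{proof}
Note that $r\leq\kappa/8\leq L/16$. Since $\kappa<s_E(G,L)$ and $G$ is finite, a small perturbation and rescaling gives maps $f_w$ as in Definition \ref{spread}, with constant $\kappa$, that all take values in one $E_i$. Extend each $f_w$ by zero to $G$, and then linearly to $\R^G$.

Let $V=l^1(G,E_i)$, and let $\Psi$ be as in Lemma \ref{mazur}. Choose $N\geq|G|$ such that $N+\dim V=2l$ is even. Regard $P_L(G)$ as a polyhedron in $\R^N$, and choose an open neighbourhood $U$ with a retraction $\rho=(\rho_w)_{w\in G}:U\to P_L(G)$. Put $\Omega=U\times V$.

\smallskip
\emph{Step 1: mixing the local maps.} For $u\in U$ and $y\in P_r(G)$ define
$$
\bar d(u,y)=\sum_{w,g\in G}\rho_w(u)\,y_g\,d(w,g),\qquad F(u,y)=\big(\rho_w(u)f_w(y)\big)_{w\in G}\in V .
$$
Both maps are continuous, and affine in $y$. Call a vertex $g$ \emph{visible from $u$} if $\bar d(u,g)<2L$. The support of $\rho(u)$ has diameter at most $L$, so a visible vertex lies in $B(w,3L)$ whenever $\rho_w(u)>0$. As the $\rho_w(u)$ sum to one, visible vertices $g,g'$ satisfy
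\begin{equation}\label{upper}
\|F(u,g)-F(u,g')\|\leq d(g,g')
\end{equation}
and
\begin{equation}\label{lower}
d(g,g')>L\quad\Longrightarrow\quad\|F(u,g)-F(u,g')\|\geq\kappa .
\end{equation}
Suppose that $y,y'$ lie in a common simplex of $P_r(G)$ and that $\bar d(u,y)<3L/2$. The function $\bar d(u,\cdot)$ varies by at most $r$ on the simplex, so all its vertices are visible from $u$. By \eqref{upper} and convexity,
\begin{equation}\label{slow}
|\bar d(u,y)-\bar d(u,y')|\leq r,\qquad\|F(u,y)-F(u,y')\|\leq r .
\end{equation}

\smallskip
\emph{Step 2: the point $\beta(z)$.} For $z=(u,v)\in\Omega$ and $g\in G$ put
$$
\lambda_g(z)=\max\{2L-\bar d(u,g),0\}\cdot\max\{\kappa/2-\|v-F(u,g)\|,0\}.
$$
By \eqref{lower}, the set $Y(z)=\{g~|~\lambda_g(z)>0\}$ has diameter at most $L$. When it is non-empty it spans a simplex $\Sigma(z)$ of $P_L(G)$, and we set
$$
\beta(z)=\lambda(z)\Big/\sum_g\lambda_g(z)\ \in\Sigma(z).
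$$
The map $\beta$ is continuous on its open domain. Consider the open set
$$
O=\{(y,u,v)\in P_r(G)\times\Omega~|~\bar d(u,y)<3L/2,\ \|v-F(u,y)\|<\kappa/4\}.
$$
If $(y,z)\in O$, then \eqref{slow} shows that every vertex in the support of $y$ belongs to $Y(z)$. So $\beta(z)$ is defined, $y\in\Sigma(z)$, and
$$
\beta_t(y,z):=(1-t)\beta(z)+ty\in\Sigma(z)\qquad(0\leq t\leq1).
$$
Since $\rho$ fixes $P_L(G)$, it follows that
\begin{equation}\label{near}
\bar d(\beta_t(y,z),y)\leq L\quad\text{for }(y,z)\in O.
\end{equation}
By uniform continuity there is $\delta>0$ such that the closed $\delta$-neighbourhood $U_\delta$ of $P_L(G)$ lies in $U$, and
\begin{equation}\label{delta}
|\bar d(u,y)-\bar d(u',y)|\leq L/4\quad\text{if }u'\in P_L(G),\ |u-u'|\leq\delta,\ y\in P_r(G).
\end{equation}

\smallskip
\emph{Step 3: the projections.} Let $\gamma_0,\dots,\gamma_{2l}$ be anticommuting self-adjoint unitaries in $M_k(\C)$, where $k=2^l$. The Bott projection $\xi\mapsto\frac12(1+\sum\xi_j\gamma_j)$ on $S^{2l}$ is $\frac12$-Lipschitz. Compose it with the $2\pi$-Lipschitz map $\R^{2l}\to S^{2l}$ that sends $\zeta$ to
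$$
\big(\cos(2\pi|\zeta|),\ \sin(2\pi|\zeta|)\,\zeta/|\zeta|\big)
$$
if $|\zeta|\leq\frac12$, and to $(-1,0)$ otherwise. The result is a $\pi$-Lipschitz projection valued map $b$ on $\R^{2l}$. It equals a constant $b_\infty$ for $|\zeta|\geq\frac12$, and $[b]-[b_\infty]$ generates $K^0(\R^{2l})$.

Identify $\R^{2l}$ with $\R^N\oplus l^2(G,W_i)$, and define
$$
e_t(y,z)=\begin{cases}
b\Big(\dfrac{u-\beta_t(y,z)}{\delta},\ \Psi\Big(\dfrac{4(v-F(u,y))}{\kappa}\Big)\Big)&(y,z)\in O,\\[2mm]
b_\infty&\text{otherwise.}
\end{cases}
$$
Suppose that $e_t(y,z)\neq b_\infty$. Then $|u-\beta_t(y,z)|\leq\delta/2$ and $\|v-F(u,y)\|\leq\kappa/16$. By \eqref{near} and \eqref{delta}, the point $(y,z)$ therefore lies in
$$
C=\{(y,u,v)~|~u\in U_\delta,\ \bar d(u,y)\leq5L/4,\ \|v-F(u,y)\|\leq\kappa/16\}.
$$
This is a compact subset of $O$ that does not depend on $t$. Hence $e_t(y,z)$ is jointly continuous in $(t,y,z)$ and equals $b_\infty$ off $C$. We take $e=e_0$.

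\smallskip
\emph{Step 4: verification.} A vertex $y$ with $e(y,z)\neq b_\infty$ belongs to $Y(z)$, which proves (ii).

For (i), we may assume that $(y,z)\in C$: if neither $(y,z)$ nor $(y',z)$ is in $C$, both values are $b_\infty$. By \eqref{slow} we then have $(y',z)\in O$. At $t=0$ the first argument of $b$ is $(u-\beta(z))/\delta$ for both $y$ and $y'$. The second arguments differ by at most $\omega(4r/\kappa)=\omega(4/r)$, by \eqref{slow} and Lemma \ref{mazur}. This proves (i).

For (iii), we claim that
$$
e_1(y,u,v)=b\big((u-y)/\delta,\ \Psi(4(v-F(u,y))/\kappa)\big)
$$
on the whole of $P_r(G)\times\Omega$. Indeed, where the right side differs from $b_\infty$ we have $\|v-F(u,y)\|\leq\kappa/16$, and $\bar d(u,y)\leq r+L/4$ by \eqref{delta}, so the point lies in $O$.

Shrinking $F$ linearly to zero is a further compactly supported homotopy, ending at $b((u-y)/\delta,\Psi(4v/\kappa))$. Since $\Psi$ has degree $\pm1$, the map $(u,v)\mapsto b(u/\delta,\Psi(4v/\kappa))$ defines a generator of $K^0(B)$, where $B=\{|u|<\delta\}\times V$. Thus $[e]-[b_\infty]$ is the class $\theta$ of Fact \ref{pd} for $P=P_r(G)\times\{0\}$.

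If $x/\theta=0$, then $x$ maps to zero in the $K$-homology of a compact subset of $\Omega$. The map $(u,v)\mapsto\rho(u)$ from $\Omega$ to $P_L(G)$ restricts to the inclusion on $P_r(G)$, so $x$ maps to zero in $K_*(P_L(G))$.
\end{proof}

\section{Ghost operators}\label{ghostsec}

An operator $T\in C^*(X)$ is a \emph{ghost} if $\|T\chi_{B(x,R)}\|\to0$ as $x\to\infty$, for every $R$. The ghosts form a closed ideal $I_G$. We use a version of this notion adapted to a sequence of scales.

\begin{definition}\label{adm}
A sequence $(n_j,L_j)$, with $n_j$ strictly increasing, is \emph{admissible} for $X$ if:
\begin{enumerate}[(i)]
\item $s_E(G_{n_j},L_j)\to\infty$;
\item for every $q$ there are $m,S$ such that, for all large $j$, each ball of radius $2L_j$ in $G_{n_j}$ is $(q,m,S)$-decomposable.
\end{enumerate}
An operator $T\in C^*(X)$ is \emph{negligible} for this sequence if
$$
\max\{\|T\chi_Y\|~|~Y\subseteq G_{n_j},\ \diam(Y)\leq L_j\}\to0\quad\text{as }j\to\infty .
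$$
\end{definition}

Both injectivity and the failure of surjectivity will come from the next theorem.

\begin{theorem}\label{key}
Let $(n_j,L_j)$ be admissible, and let $x\in KX_*(X)$ be represented by $(x_n)$. Suppose that $\mu(x)$ is represented by a cycle $w^0+w$ over $C^*(X)$ in which all entries of $w$ are negligible. Then $x_{n_j}$ maps to zero in $K_*(P_{L_j}(G_{n_j}))$ for all large $j$.
\end{theorem}

After discarding finitely many terms, we can apply Proposition \ref{dual} to each $(G_{n_j},L_j)$. This gives $r_j$, $\Omega_j$, $k_j$, $e_j$ and $b_{\infty,j}$, where $r_j\to\infty$ and $\epsilon_j:=\pi\,\omega(4/r_j)\to0$. The map $e_j$ extends continuously over the one point compactification $\Omega_j^+$. For $z\in\Omega_j^+$, let $\hat e_j(z)$ be the projection on $\mathcal H_{n_j}\otimes\C^{k_j}$ that acts by $e_j(y,z)$ over each vertex $y$.

\begin{lemma}\label{comm}
For each $q$ there is $m$ such that, for all large $j$,
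$$
\|[T\otimes1,\hat e_j(z)]\|\leq2m\epsilon_j\|T\|
$$
for all $z\in\Omega_j^+$ and all operators $T$ on $\mathcal H_{n_j}$ of propagation at most $q$.
\end{lemma}

\begin{proof}
Take $m,S$ from Definition \ref{adm} (ii) for the parameter $2q$. Let $j$ be large enough for that condition to apply, and for $S+q\leq r_j$. The commutator, which we call $c$, has propagation at most $q$. It is unchanged when a constant matrix is subtracted from $e_j(\cdot,z)$. Subtracting $b_{\infty,j}$ and using Proposition \ref{dual} (ii) shows that $c=c\chi_B$ for some ball $B$ of radius $2L_j$.

Take a $(2q,m,S)$-decomposition of $B$. Let $Y$ be one of its sets and $y_0\in Y$. Every vertex $y$ within distance $q$ of $Y$ satisfies $d(y,y_0)\leq r_j$, so $\|e_j(y,z)-e_j(y_0,z)\|\leq\epsilon_j$. Subtracting $e_j(y_0,z)$ therefore gives $\|c\chi_Y\|\leq2\epsilon_j\|T\|$.

As $Y$ runs over the sets of one colour, the operators $c\chi_Y$ have orthogonal initial spaces and orthogonal ranges. Their sum thus obeys the same bound. Now add over the $m$ colours.
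\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $B_j=C(\Omega_j^+,\K_{n_j}\otimes M_{k_j}(\C))$. By Lemma \ref{comm} and density, the formula
$$
\alpha(T)=[(T_{n_j}\otimes1)\hat e_j]
$$
defines a $*$-homomorphism $\alpha:C^*(X)\to\prod B_j/\oplus B_j$. The group $K_*(B_j)=K^*(\Omega_j^+)$ is the direct sum of $K^*(\Omega_j)$ and the classes of constant functions. Composing $\alpha_*$ with the map \eqref{coord} and the projections onto the first summands gives a homomorphism
$$
\sigma:K_*(C^*(X))\to\frac{\prod K^*(\Omega_j)}{\oplus K^*(\Omega_j)} .
$$
We compute $\sigma(\mu(x))$ in two ways.

First, for each $z$ the operator $\hat e_j(z)-1\otimes b_{\infty,j}$ has norm at most one and is supported on a set of diameter at most $L_j$. Hence $\alpha(T)=[T_{n_j}\otimes b_{\infty,j}]$ whenever $T$ is negligible. The cycle $w^0+\alpha(w)$ thus lifts to a sequence of constant functions, and so $\sigma(\mu(x))=0$.

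Second, let $R$ be the scale of $(x_n)$ and take $a^0+a$ as in Fact \ref{loc}. For large $j$ we have $R\leq r_j$, so we may restrict $e_j$ to $P_R(G_{n_j})\times\Omega_j^+$ and form $\tilde e_j$. Each point of $Z_{n_j}$ shares a simplex with its assigned vertex, so $\|\tilde e_j-\hat e_j\|\leq\epsilon_j$. The entries of $a$ can be approximated, uniformly in $n$ and $t$, by operators of bounded propagation in $G_n$. Lemma \ref{comm} therefore gives
$$
\sup_{t\geq0}\ \sup_{z\in\Omega_j^+}\|[a_{n_j}(t)\otimes1,\tilde e_j(z)]\|\to0\quad\text{as }j\to\infty .
$$
It follows that, for all large $j$,
$$
t\mapsto a^0+(a_{n_j}(t)\otimes1)\tilde e_j\qquad(0\leq t<\infty)
$$
is a continuous path of approximate cycles over $B_j$, with uniformly small error. Its class is independent of $t$. At $t=0$ these elements lift $a^0+\alpha(a(0))$, which represents $\alpha_*(\mu(x))$. For large $t$ the class is $x_{n_j}/[e_j]$, by Fact \ref{loc} (ii). Hence
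$$
\sigma(\mu(x))=\big[\,x_{n_j}/([e_j]-[b_{\infty,j}])\,\big].
$$

Comparing the two computations, these slant products vanish for all large $j$. Proposition \ref{dual} (iii) finishes the proof.
\end{proof}

We also need a supply of ghosts. Let $X$ be a weak expander, let $p_n$ be the projection onto the kernel of the normalized Laplacian of $G_n$, and let $q_1$ be a rank one projection on $\Hi$. By the spectral gap, the \emph{Kazhdan projection} $p=\oplus_n p_n\otimes q_1$ lies in $C^*(X)$. It satisfies $\mathrm{rk}[p]=[1,1,\dots]$. The kernel is spanned by the square root of the degree function, so for $Y\subseteq G_n$
\begin{equation}\label{vol}
\|p\chi_Y\|^2=\vol(Y)/\vol(G_n),
\end{equation}
where $\vol$ denotes the sum of the degrees.

\begin{lemma}\label{kaz}
The Kazhdan projection is a ghost if $X$ is an expander, or a weak expander whose girths are finite and tend to infinity.
\end{lemma}

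\begin{proof}
The first case is clear from \eqref{vol}. For the second, fix integers $\ell>R\geq0$. For large $n$ and any $x\in G_n$, the subgraph induced on $B(x,\ell)$ is a tree, which we root at $x$. It has vertices at depth $\ell$, because $G_n$ is not a tree.

Let $C$ be the non-empty set of vertices at depth $R+1$ that lie on a geodesic from $x$ to depth $\ell$. Let $Y$ consist of $C$, all descendants of $C$, and all vertices outside $B(x,\ell)$. Exactly $|C|$ edges leave $Y$. Moreover $\vol(Y)\geq(\ell-R)|C|$, and $Y$ is disjoint from $B(x,R)$. The spectral gap $c$, applied to the indicator function of $Y$, gives
$$
|C|\geq c\,\frac{\vol(Y)\vol(G_n\setminus Y)}{\vol(G_n)}\geq c(\ell-R)|C|\,\|p\chi_{B(x,R)}\|^2 .
$$
As $\ell$ is arbitrary, $p$ is a ghost.
\end{proof}

\section{Injectivity and surjectivity of the coarse assembly map}\label{mainsec}

It remains to choose admissible sequences to which Theorem \ref{key} applies.

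\begin{proof}[Proof of Theorem \ref{main}]
We begin with (ii). Represent $x$ by $(x_n)$ at scale $R$, and $\mu(x)$ by a cycle $w^0+w$ over $I_G$. Suppose that $x$ is not a multiple of $\pt$. For each integer $q\geq 1$, let $m_q,S_q$ be given by tameness. For each $j\geq1$ choose $L_j$ with $\liminf_ns_E(G_n,L_j)>j+R$; in particular $L_j>R$.

By Lemma \ref{basic} (iii), there are infinitely many $n$ for which $x_n$ has non-zero image in $K_*(P_{L_j}(G_n))$. Choose such an $n=n_j>n_{j-1}$, so large that:
\begin{itemize}
\item $s_E(G_{n_j},L_j)>j$;
\item the balls of radius $2L_j$ in $G_{n_j}$ are $(q,m_q,S_q)$-decomposable for $q=1,\dots,j$;
\item $\|T\chi_Y\|<1/j$ for each entry $T$ of $w$ and each $Y\subseteq G_{n_j}$ of diameter at most $L_j$.
\end{itemize}
Then $(n_j,L_j)$ is admissible and the entries of $w$ are negligible. This contradicts Theorem \ref{key}, and (ii) is proved.

If $\mu(x)=0$, then $x$ is a multiple of $\pt$ by (ii), and so $x=0$ by Lemma \ref{basic} (i). This proves (i).

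For (iii), note first that $\mathrm{rk}(\mu\pt)=0$. So (ii) shows that a class coming from $K_0(I_G)$ can lie in the image of $\mu$ only if its rank is zero.

Let $p$ be a non-compact ghost projection. By functional calculus on its compressions, it differs by a compact operator from a projection $(p'_n)\in A\cap I_G$. The set $J=\{n~|~p'_n\neq0\}$ is infinite. Thus $\mathrm{rk}[p]\neq0$, and $[p]$ is not in the image of $\mu$.

Now identify $\Hi\otimes\Hi$ with $\Hi$, and let $q_m$ be a projection of rank $m$ on $\Hi$. For non-negative integers $(m_n)_{n\in J}$, the operator $\oplus_{n\in J}p'_n\otimes q_{m_n}$ is a ghost projection in $A$, and its class depends additively on $(m_n)$. We get a homomorphism $\prod_J\Z\to K_0(I_G)$, under which $(m_n)$ goes to a class of rank $[m_n\operatorname{rank}(p'_n)]$. If $(m_n)$ has infinite support, this class is outside the image of $\mu$. If it has finite support, the class is a multiple of $\mu\pt$. Hence $\prod_J\Z/\oplus_J\Z$ embeds in the cokernel. The last sentence of (iii) is Lemma \ref{kaz}.
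\end{proof}

\begin{proof}[Proof of Theorem \ref{onescale}]
Choose $(n_j,L_j)$ with $L_j\leq\frac12\log_D|G_{n_j}|$ and $s_E(G_{n_j},L_j)\to\infty$. Then $L_j\to\infty$, so we may assume that $n_j$ is strictly increasing. As the degrees are bounded, the sequence is admissible.

A subset of $G_{n_j}$ of diameter at most $L_j$ has at most $D^{L_j+1}\leq D|G_{n_j}|^{1/2}$ points. By \eqref{vol}, the Kazhdan projection $p$ is therefore negligible. If $[p]=\mu(x)$, Theorem \ref{key} gives $\mathrm{ind}(x_{n_j})=0$ for large $j$. But \eqref{rank} gives $\mathrm{ind}(x_n)=1$ for large $n$, a contradiction.
\end{proof}

\section{An expander satisfying the coarse Baum-Connes conjecture}\label{sharpsec}

In this section we prove Theorem \ref{sharp}. The example consists of the mapping telescopes of a tower of expanders.

Let $Y_i$ be the Cayley graph of $SL_3(\Z/2^i\Z)$ with respect to the standard elementary matrices, so that $Y_0$ is a single vertex. Reduction $\varpi:Y_i\to Y_{i-1}$ is onto and $1$-Lipschitz, and its fibres have between $2$ and $2^9$ elements. By property (T), the $Y_i$ have Cheeger constants at least some $\eta>0$ (see \cite{Lub}).

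For $n\geq1$, form $G_n$ from $Y_0\sqcup\dots\sqcup Y_n$ by joining each $x\in Y_i$, $i\geq1$, to $\varpi(x)$. Write $o_n$ for the vertex $Y_0$ of $G_n$, and put $\varpi(o_n)=o_n$. The space $X=\sqcup G_n$ has bounded degree, and the map $\varpi:G_n\to G_n$ satisfies
\begin{equation}\label{contract}
d(\varpi x,\varpi y)\leq d(x,y),\qquad d(x,\varpi x)\leq1,\qquad\varpi^n(G_n)=\{o_n\}.
\end{equation}

\begin{lemma}\label{isexp}
The space $X$ is an expander.
\end{lemma}

\begin{proof}
For $f:G_n\to\R$, put $m_i=\sum_{x\in Y_i}|f(x)|$ and $v_i=\sum_{x\in Y_i}|f(x)-f(\varpi x)|$. Fibres have at least two elements, so $2m_{i-1}\leq m_i+v_i$. Summing over $1\leq i\leq n$ gives $\sum_{i<n}m_i\leq m_n+\sum_iv_i$, whence
$$
\|f\|_1\leq2m_n+\sum_iv_i .
$$
Let $Y\subseteq G_n$ have $|Y|\leq|G_n|/2$, and let $\partial Y$ be its edge boundary. Take $f$ to be the indicator function of $Y$ or of its complement, chosen so that $m_n\leq|Y_n|/2$. Then $m_n\leq|\partial Y|/\eta$ and $\sum v_i\leq|\partial Y|$. Thus
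$$
|Y|\leq\|f\|_1\leq(1+2/\eta)|\partial Y| .
$$
Cheeger's inequality now gives a uniform spectral gap.
\end{proof}

The next proof is an instance of the coarse homotopy invariance of Higson and Roe \cite{HR}. The Eilenberg swindle is short here, so we give it in full.

\begin{proposition}\label{iso}
The coarse assembly map for $X$ is an isomorphism.
\end{proposition}

\begin{proof}
By \eqref{contract}, $\varpi^t$ and $\varpi^{t+1}$ are contiguous simplicial maps $P_R(G_n)\to P_{R+1}(G_n)$. The inclusion of these complexes is therefore null-homotopic. By Lemma \ref{basic} (ii), $KX_1(X)=0$, and every $x\in KX_0(X)$ is represented by a sequence $(m_n[o_n])$ with $m_n\in\Z$. If $\mu(x)=0$, then $m_n=0$ for large $n$ by \eqref{rank}, and $x=0$ by Lemma \ref{basic} (iii) and (i). So $\mu$ is injective.

Let $A_0\cong\prod_n\K(\Hi)$ be the corner of $A$ supported on the vertices $o_n$. Then $K_1(A_0)=0$ and $K_0(A_0)=\prod\Z$, and the image of $K_0(A_0)$ in $K_0(C^*(X))$ consists of the classes $\mu((m_n[o_n]))$. By Lemma \ref{basic} (i), it suffices to show that $K_*(A_0)\to K_*(A)$ is onto.

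Identify $\Hi\otimes l^2(X)\otimes l^2(\Z)$ with $\Hi$. For $0\leq t\leq n$, define an isometry $V_{n,t}$ of $\mathcal H_n$ by
$$
V_{n,t}(\delta_x\otimes\xi)=\delta_{\varpi^tx}\otimes(\xi\otimes\delta_x\otimes\delta_t).
$$
For fixed $n$ these isometries have orthogonal ranges. By \eqref{contract}, conjugating by them does not increase propagation. We therefore have $*$-homomorphisms $A\to A$ given by
$$
\phi(T)_n=V_{n,0}T_nV_{n,0}^*,\qquad\phi'(T)_n=V_{n,n}T_nV_{n,n}^*,\qquad\Phi(T)_n=\sum_{0<t<n}V_{n,t}T_nV_{n,t}^* .
$$
The partial isometry $W=\oplus_n\sum_{t=0}^{n-1}V_{n,t+1}V_{n,t}^*$ has propagation at most one, so it is a multiplier of $A$. Its initial projection acts as a unit on the image of $\phi+\Phi$, and
$$
W(\phi+\Phi)(T)W^*=(\Phi+\phi')(T).
$$
Both sums are orthogonal, so $\phi_*+\Phi_*=\Phi_*+\phi'_*$ on $K$-theory. The map $\phi$ is conjugation by an isometry of propagation zero, so $\phi_*$ is the identity. Hence $\phi'_*$ is the identity too. As $\phi'$ takes values in $A_0$, the proof is complete.
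\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Lemma \ref{isexp} and Proposition \ref{iso} give the first statement. For the second, let $D$ bound the degrees in $X$, and replace each edge by a path of fixed length $k$. The new space is an expander and is coarsely equivalent to $X$, so its assembly map is an isomorphism.

A ball of radius $L$ in it has at most $D^{L/k+2}$ vertices of degree greater than two. For $t\geq4$, each branch set of a $K_t$ minor must contain such a vertex. Hence $\limsup_L(\log h(L))/L\leq(\log D)/k$, which is at most $\epsilon$ for large $k$.
\end{proof}

\appendix

\section{The maximal case in unbounded degree}\label{maxsec}

Without a bound on the degrees it is not clear that $\C[X]$ has a maximal $C^*$-norm. The following shows that no choice of completion extends the third part of \cite[Theorem 1.5]{WY1} to that setting.

\begin{proposition}
There is a space of graphs $X$ with large girth and the following property. Let $B$ be the completion of $\C[X]$ in any $C^*$-norm that dominates the norm of $C^*(X)$. Then no homomorphism $KX_0(X)\to K_0(B)$ lifting $\mu$ is surjective.
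\end{proposition}

\begin{proof}
Take non-bipartite Ramanujan graphs $G_n$ from \cite{LPS}, with both degree and girth tending to infinity. The averaging operator $M_n$ of $G_n$ has the simple eigenvalue $1$, and its other eigenvalues have modulus at most some $\lambda_n\to0$. We may assume that $0<\lambda_n<1/2$. Put
$$
M^{(N)}=\bigoplus_{n\geq N}M_n\otimes q_1,\qquad
\Lambda^{(N)}=\bigoplus_{n\geq N}\lambda_n1\otimes q_1,\qquad
T=\bigoplus_n\frac{M_n^2-M_n}{\lambda_n}\otimes q_1 .
$$
These operators belong to $\C[X]$, and $(M^{(N)})^2-M^{(N)}=\Lambda^{(N)}T$.

The elements of $\C[X]$ of propagation zero already form a $C^*$-algebra, so $\|\Lambda^{(N)}\|_B=\sup_{n\geq N}\lambda_n\to0$. For large $N$, the self-adjoint element $M^{(N)}$ therefore does not have $1/2$ in its spectrum in $B$. Its spectral projection for $(1/2,\infty)$ maps to $\oplus_{n\geq N}p_n\otimes q_1$ in $C^*(X)$. By Lemma \ref{kaz} this is a non-compact ghost projection, so by Theorem \ref{main} its class is not in the image of $\mu$.
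\end{proof}

\end{document}
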